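# Power savings for prime factors of Lucas numbers and in Szpiro's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $c>0$ such that the greatest prime factor of $2^n-1$ exceeds $n^{1+c}$ for all large $n$. The same holds for every Lucas or Lehmer sequence. We also prove that $\log|\Delta|\ll N^{1-c}$ for every elliptic curve over $\mathbb Q$ of minimal discriminant $\Delta$ and conductor $N$. Both results are unconditional. They follow from a power saving in $p$ for linear forms in $p$-adic logarithms, obtained by working in a number field of degree $\asymp\log p$ and bounded root discriminant.

## 1. Introduction

Let $P(m)$ denote the greatest prime factor of $m$. All constants in this paper are effective.

### Lucas and Lehmer numbers

Bang and Zsigmondy proved that $P(a^n-b^n)\ge n+1$ for $n>2$. Erdős conjectured in 1965 that $P(2^n-1)/n\to\infty$. Stewart [St] proved this, showing for fixed integers $a>b>0$ and large $n$ and $p$ that
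$$P(a^n-b^n)>n\exp\Big(\frac{\log n}{104\log\log n}\Big),\qquad \operatorname{ord}_p(a^{p-1}-b^{p-1})<p\exp\Big(\frac{-\log p}{52\log\log p}\Big)\log a .$$
He also treated Lucas and Lehmer numbers. Bilu, Gun and Hong [BGH] gave a uniform explicit version, and [X] contains a recent account. These lower bounds have size $n^{1+o(1)}$. A fixed exponent greater than $1$ for all large $n$ was known only conditionally: Murty and Wong [MW] derived $n^{2-\varepsilon}$ from the $abc$ conjecture.

Write $\Phi_n(\alpha,\beta)$ for the homogeneous cyclotomic polynomial.

**Theorem 1.** *There is an absolute constant $c>0$ with the following property. Let $(\alpha+\beta)^2$ and $\alpha\beta$ be nonzero coprime integers, with $\alpha/\beta$ not a root of unity. Then*
$$P(\Phi_n(\alpha,\beta))>n^{1+c}\qquad\text{for all } n>n_0(\alpha,\beta).$$
*In particular, for integers $a>b>0$ we have $P(a^n-b^n)>n^{1+c}$ for all large $n$. Moreover, $\operatorname{ord}_p(a^{p-1}-b^{p-1})<p^{1-c}$ for all large primes $p$.*

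### Elliptic curves

Szpiro's conjecture predicts $\log|\Delta|\ll\log N$. For arbitrary $E/\mathbb Q$, Murty and Pasten [MP] proved $\log|\Delta|\ll N\log N$. Pasten [P2] recently improved this to $N\log\log N$, and to $N$ for semistable curves. Power savings were known for special families, such as Frey curves (Stewart and Yu [SY]).

**Theorem 2.** *There is an absolute constant $c>0$ such that every elliptic curve over $\mathbb Q$ satisfies*
$$\log|\Delta|\ll N^{1-c}.$$

The constant $c$ is very small. Theorem 2 concerns the discriminant only, whereas [MP] and [P2] also bound the Faltings height.

Subexponential $abc$ bounds over $\mathbb Q$ have recently been announced by Zhang and in [A]. I know only their statements, as given in [A], and do not use them. Those statements apply to Frey curves and to the radical of $2^n-1$, and do not yield either theorem above.

### The $p$-adic estimate

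For a number field $K$, let $\|\cdot\|_v$ be the usual normalised absolute values satisfying the product formula. For a finite nonempty set $\Omega\subset K^*$ put
$$H_K(\Omega)=\sum_v\max_{\gamma\in\Omega}\big|\log\|\gamma\|_v\big|,\qquad h^*(\Omega)=\frac{H_K(\Omega)}{[K:\mathbb Q]}.$$
The quantity $h^*$ is independent of $K$ and is subadditive on product and quotient sets. For one element, $h^*(\gamma)=2h(\gamma)$, where $h$ is the Weil height.

Let $n\geq 1$ and $V\ge1$. A finitely generated group $\Gamma\subset K^*$ has **type $(n,V)$** if it has rank $n$ and, for every $L\ge1$, contains a set $\Omega$ with
$$h^*(\Omega)\le nL,\qquad \#\Omega\ge L^n/V.$$
For example, multiplicatively independent $\alpha_1,\dots,\alpha_n$ generate a group of type $(n,\max(1,\prod 2h(\alpha_i)))$. To see this, take exponents $0\le a_i\le L/(2h(\alpha_i))$.

**Theorem 3.** *For each $D_0$ there are $C>0$ and $0<\delta<1$ with the following property. Let $[K_0:\mathbb Q]\le D_0$, let $\mathfrak p\mid p$ be a prime of $K_0$, and let $\Gamma\subset K_0^*$ be a group of $\mathfrak p$-adic units of type $(n,V)$. Suppose that $\gamma^g\equiv1\pmod{\mathfrak p}$ for all $\gamma\in\Gamma$, where $1\le g\le p+1$. Let $\xi\in\Gamma\setminus\{1\}$ and $B=\max(3,h(\xi))$.*

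*(a) We have $\operatorname{ord}_{\mathfrak p}(\xi-1)\le C^n\,g\,V\log^{14}(pVB)$.*

*(b) Suppose that $g=p-1$, or that $g=p+1$ and some integer of absolute value at most $p^\delta$ is a quadratic nonresidue modulo $p$. Then*
$$\operatorname{ord}_{\mathfrak p}(\xi-1)\le (Cn)^n\,p^{1-\delta}\,V\log^{14}(pVB).$$

### The method

Bosser and Surroca [BS], following Manin, apply Baker's method over a varying auxiliary field of controlled discriminant. They control the generators of the relevant group through the leading-term formula for an $L$-function and Minkowski's theorem. Our argument has analogous steps for the multiplicative group. There the Birch and Swinnerton-Dyer formula is replaced by the class number formula, which is a theorem.

Our auxiliary field supplies extra logarithms. Adding logarithms artificially is Stewart's idea [St]; he adds about $\log p/\log\log p$ small primes. We add a unit group of rank $m\asymp\log p$ and regulator $e^{O(m)}$, taken from a class field tower. Towers with prescribed split primes were similarly decisive in the disproof of the unit distance conjecture [U].

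To benefit from these units we need an estimate that depends on a count of group elements, rather than on a product of heights of generators. Section 3 proves one by the extrapolation and Kummer descent of Baker and Stark, as developed by Matveev and Yu. The use of a cubic field in Section 7 is in the spirit of [P1].

## 2. Two lemmas from the geometry of numbers

Let $\Delta_K$ be the absolute value of the discriminant of $K$.

**Lemma 4.** *Let $K$ have degree $D$. Let $S$ be a finite set of places containing the infinite ones, let $v_0$ be an infinite place, and put $n=\#S-1$. For every $L>0$ there is a set $\Omega$ of at least $L^n/R_S$ $S$-units satisfying*
$$\big|\log\|y\|_v\big|\le L\qquad(v\in S\setminus\{v_0\}).$$
*This set has $H_K(\Omega)\le2nL$. Here $R_S$ is the $S$-regulator, and*
$$R_S\le \Delta_K^{1/2}\Big(\frac{e\log\Delta_K}{2(D-1)}\Big)^{D-1}\prod_{\mathfrak q\in S\text{ finite}}\log N\mathfrak q, \tag{1}$$
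*with the middle factor omitted if $D=1$.*

*Proof.* In the coordinates $v\ne v_0$, the logarithms of the $S$-units form a lattice of covolume $R_S$. By averaging, some translate of $[0,L]^n$ contains at least $L^n/R_S$ lattice points. Subtract one of these points from all of them. The product formula bounds the coordinate at $v_0$ by $nL$.

Next, $R_S\le h_KR_K\prod\log N\mathfrak q$, where $h_K$ is the class number and $R_K$ the regulator. The class number formula and the inequality $w_K\le2^{r_1}(2\pi)^{r_2}$ give $h_KR_K\le\Delta_K^{1/2}\operatorname{Res}_{s=1}\zeta_K$. By Louboutin [L], this residue is at most the middle factor of (1). ∎

**Lemma 5.** *Let $G\subset K^*$ be free of rank $r$, with $H_K(\gamma)\ge1$ for all $\gamma\in G\setminus\{1\}$. Then $G$ has a basis in which the coordinates of each $\gamma$ have absolute value at most $(r!)^2H_K(\gamma)$.*

*Proof.* The function $H_K$ extends to a norm $|\cdot|$ on $G\otimes\mathbb R$. Let $\mathcal B$ be its unit ball, and give $G$ covolume $1$. Minkowski's second theorem and Mahler's basis lemma [C, Chapters V and VIII] give a basis $y_1,\dots,y_r$ with $\operatorname{vol}(\mathcal B)\prod|y_j|\le2^rr!$.

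Let $\gamma\ne1$ have $i$-th coordinate $a_i$. The ball $\mathcal B$ contains the convex hull of $\pm\gamma/|\gamma|$ and the $\pm y_j/|y_j|$ with $j\ne i$. This hull has volume $2^r|a_i|/(r!\,|\gamma|\prod_{j\ne i}|y_j|)$. Hence $|a_i|\le(r!)^2|\gamma|/|y_i|$. ∎

## 3. A counting criterion

Let $K$ have degree $D$, and let $\mathfrak p\mid p$ have ramification index $e_{\mathfrak p}$. Put $\ell=2$ if $p$ is odd and $\ell=3$ if $p=2$. Assume that $K$ contains the $\ell$-th roots of unity. Write $\mathcal O_{\mathfrak p}$ for the valuation ring of $K_{\mathfrak p}$, and put
$$\nu(y)=\operatorname{ord}_{\mathfrak p}(y)\log N\mathfrak p.$$
Fix a positive integer $\kappa$ such that
$$\kappa\ge \frac{2e_{\mathfrak p}}{p-1},\qquad Q:=\kappa\log N\mathfrak p\ge2D.$$

**Proposition 6.** *Let $\Gamma\subset K^*$ be a finitely generated group of $\mathfrak p$-adic units, of rank $r\ge1$, whose image modulo $\mathfrak p^\kappa$ has order at most $g$. Let $\xi\in\Gamma\setminus\{1\}$, let $\Omega\subset\Gamma$ be finite, and let $H\ge\max(Q,H_K(\Omega))$. Let $W$ be an integer with*
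$$W\ge\max\big(10^4,\ r,\ Q,\ \log H,\ \log(1+H_K(\xi))\big).$$
*If*
$$\#\Omega\ge g\,W^6\,(2^{11}H/Q)^{r-1}, \tag{2}$$
*then $\nu(\xi-1)\le3^rW^7H$.*

*Proof.*

**Step 0: preliminaries.** The logarithm is an isometric isomorphism from $1+\mathfrak p^\kappa\mathcal O_{\mathfrak p}$ onto $\mathfrak p^\kappa\mathcal O_{\mathfrak p}$. For $\eta$ in the first group and $z\in\mathbb Z_p$, put $\eta^z=\exp(z\log\eta)$. Note that $1/\ell\in\mathbb Z_p$.

Let $\Theta\subset K\cap(1+\mathfrak p^\kappa\mathcal O_{\mathfrak p})$ be finite, and suppose that $\phi=\sum_{\eta\in\Theta}n_\eta\eta^z\ne0$, where $n_\eta\in\mathbb Z$. For an integer $z\ge0$, the product formula gives
$$\nu(\phi)\le D\log\sum|n_\eta|+zH_K(\Theta). \tag{3}$$
If $0\le z\in\ell^{-1}\mathbb Z$ and $\Theta$ generates a group of rank at most $r$, then (3) holds with its right side multiplied by $\ell^r$. Indeed, apply the product formula in $K(\Theta^{1/\ell})\subset K_{\mathfrak p}$, which has degree at most $\ell^r$ over $K$.

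Applying (3) to $\eta-1$ gives
$$H_K(\eta)\ge Q-D\log2\ge Q/2\ge1\qquad\text{for }1\ne\eta\in K\cap(1+\mathfrak p^\kappa\mathcal O_{\mathfrak p}). \tag{4}$$

The group $G=\Gamma\cap(1+\mathfrak p^\kappa\mathcal O_{\mathfrak p})$ is free of rank $r$. We may assume $\xi\in G$, since otherwise $\nu(\xi-1)<Q$. Write $\xi=\xi_0^k$ with $k\geq 1$ and $\xi_0$ primitive in $G$, and put $Z=\nu(\log\xi_0)$. By (4) we have $k\le H_K(\xi)$. Hence
$$\nu(\xi-1)=Z+\nu(k)\le Z+W^2.$$

Let $t=\ell^J$ be the least power of $\ell$ with $t\ge40H/Q$, so that $t<120H/Q$. Put
$$T=2(r+1)t,\qquad Y=6W^4,\qquad A=YH,\qquad X=\ell^rYt.$$
Then $X\le360\cdot3^rW^4H$ and $\log X\le3W$. It therefore suffices to derive a contradiction from
$$Z\ge4W^2X. \tag{5}$$

**Step 1: coordinates.** Choose a basis $y_1,\dots,y_r$ of $G$ by Lemma 5. Let $b_1,\dots,b_r$ be the coordinates of $\xi_0$. They are coprime, so we may assume $p\nmid b_r$. For $\gamma=\prod y_i^{a_i}$ define
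$$x(\gamma)=(b_ra_i-b_ia_r)_{i<r}\in\mathbb Z^{r-1},\qquad \lambda(x)=b_r^{-1}\sum_{i<r}x_i\log y_i.$$
The linear form $\lambda$ has coefficients in $\mathfrak p^\kappa\mathcal O_{\mathfrak p}$. Since $\log\gamma-\lambda(x(\gamma))=(a_r/b_r)\log\xi_0$, we have
$$\nu\big(\log\gamma-\lambda(x(\gamma))\big)\ge Z\qquad(\gamma\in G). \tag{6}$$

Let $\mu=\binom{T+r-1}{r-1}$ be the number of monomials of degree at most $T$ in $r-1$ variables. Then
$$\mu\le(e(6t+1))^{r-1}\le(17t)^{r-1}\le(2^{11}H/Q)^{r-1}.$$
Also $8DY\le W^6$. By (2), there is a set $\Sigma\subset\Omega$ of exactly $8DY\mu$ elements, all congruent modulo $\mathfrak p^\kappa$. Fix $\gamma_0\in\Sigma$ and put $x_\gamma=x(\gamma/\gamma_0)$ for $\gamma\in\Sigma$. Each coordinate of $x_\gamma$ has absolute value at most $4(r!)^4H\cdot H_K(\xi)\le e^{W^2}$.

**Step 2: the auxiliary function.** Choose a power $\mathfrak a$ of $\mathfrak p$ with $3A<\log N\mathfrak a\le4A$. Consider the $Y\mu$ sums
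$$\sum_{\gamma\in\Sigma}c_\gamma\,x_\gamma^\tau\,(\gamma/\gamma_0)^s\qquad(|\tau|\le T,\ 1\le s\le Y). \tag{7}$$
There are more than $e^{4AY\mu}$ integer vectors $(c_\gamma)$ with $0\le c_\gamma\le e^{A/(2D)}$. Two of them give the same sums modulo $\mathfrak a$. Their difference is a nonzero vector, which we now call $(c_\gamma)$. It has $|c_\gamma|\le e^{A/(2D)}$, and every sum (7) has $\nu>3A$.

We have $\log\#\Sigma\le W^2T$ and $T\le240WH/D$. Hence
$$D\log\sum_\gamma|c_\gamma x_\gamma^\tau|\le A/2+2DW^2T\le A\qquad(|\tau|\le T). \tag{8}$$
By (3), all the sums (7) vanish.

Put $t_j=t/\ell^j$ and $Y_j=\ell^jY$. Let $I(y)$ be the set of positive integers at most $y$ that are prime to $\ell$. We prove the following statement for $0\le j\le J$.

> $(\mathrm A_j)$ There are $\gamma_j\in\Sigma$ and a nonempty set $\Sigma_j\subset\{\gamma\in\Sigma:c_\gamma\ne0\}$ with these two properties. First, $\eta_\gamma:=(\gamma/\gamma_j)^{1/\ell^j}$ lies in $K$ for every $\gamma\in\Sigma_j$. Second, the function
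> $$\phi_f(z)=\sum_{\gamma\in\Sigma_j}c_\gamma f(x_\gamma)\eta_\gamma^z$$
> vanishes on $I(Y_j)$ for every $f\in\mathcal O_{\mathfrak p}[x]$ of degree at most $2(r+1)t_j$.

By linearity it is enough to check vanishing for monomials $f$. We have just proved $(\mathrm A_0)$. At stage $j$ we have
$$H_K(\{\eta_\gamma:\gamma\in\Sigma_j\})\le2H/\ell^j. \tag{9}$$
Assume now that $(\mathrm A_j)$ holds for some $j<J$.

**Step 3: extrapolation.** Let $0\le i\le r$, and suppose that $\phi_f$ vanishes on $I(\ell^iY_j)$ whenever $\deg f\le T'$. We claim that
$$\nu(\phi_f(z))\ge10\,\ell^iA\qquad(z\in\mathbb Z_p,\ \deg f\le T'-t_j). \tag{10}$$

Put $\lambda_j(x)=\ell^{-j}\lambda(x-x_{\gamma_j})$ and
$$\psi_f(z)=\sum_{\gamma\in\Sigma_j}c_\gamma f(x_\gamma)\exp\big(z\lambda_j(x_\gamma)\big).$$
By (6), $\nu(\psi_f(z)-\phi_f(z))\ge Z$ for all $z\in\mathbb Z_p$ and all $f\in\mathcal O_{\mathfrak p}[x]$. Moreover, $\psi_f^{(k)}=\psi_{f\lambda_j^k}$. So if $\deg f\le T'-t_j$, then
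$$\nu(\psi_f^{(k)}(s))\ge Z\qquad(0\le k<t_j,\ s\in I(\ell^iY_j)).$$

List each element of $I(\ell^iY_j)$ exactly $t_j$ times, giving nodes $z_1,\dots,z_w$. Then $\ell^iYt/2\le w\le X$. Newton's interpolation formula, in terms of divided differences, reads
$$\psi_f(z)=\sum_{k=1}^{w}\psi_f[z_1,\dots,z_k]\prod_{m<k}(z-z_m)+\psi_f[z_1,\dots,z_w,z]\prod_{m\le w}(z-z_m).$$

Consider a divided difference on $k+1$ of the nodes. If these nodes all equal $s$, it is $\psi_f^{(k)}(s)/k!$. Otherwise it is the difference of two divided differences on $k$ nodes, divided by a nonzero integer of absolute value at most $X$. Every integer from $1$ to $X$ has $\nu\le D\log X\le3W^2$. By induction, the divided difference has $\nu\ge Z-3W^2k$. By (5), this is at least $wQ/2$.

For the remainder term, note that $\nu(k!)\le ke_{\mathfrak p}\log N\mathfrak p/(p-1)\le kQ/2$. So the coefficient of $z^k$ in $\psi_f$ has $\nu\ge kQ/2$. The divided difference of $z^k$ on $w+1$ points of $\mathbb Z_p$ lies in $\mathbb Z_p$, and it vanishes for $k<w$. Thus the remainder also has $\nu\ge wQ/2$.

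Since $Z\ge wQ/2\ge\ell^iYtQ/4\ge10\ell^iA$, the claim (10) follows.

Now let $f$ be a monomial of degree at most $T$ and let $s\in I(\ell^{i+1}Y_j)$. By (3), (8) and (9), a nonzero value $\phi_f(s)$ satisfies
$$\nu(\phi_f(s))\le A+2\ell^{i+1}A<10\ell^iA.$$
So (10) extends the vanishing from $I(\ell^iY_j)$ to $I(\ell^{i+1}Y_j)$, at a cost of $t_j$ in the degree. Do this for $i=0,\dots,r-1$, and then apply (10) with $i=r$. We obtain
$$\nu(\phi_f(z))\ge10\ell^rA\qquad(z\in\mathbb Z_p,\ \deg f\le(r+1)t_j).$$
For $s\in I(Y_{j+1})$ and $f$ a monomial, the fractional form of (3) shows that a nonzero $\phi_f(s/\ell)$ has $\nu\le3\ell^rA$. Therefore
$$\phi_f(s/\ell)=0\qquad(s\in I(Y_{j+1}),\ \deg f\le(r+1)t_j). \tag{11}$$

**Step 4: descent.** Partition $\Sigma_j$ according to the class of $\eta_\gamma$ in $K^*/K^{*\ell}$, and choose a representative $\gamma'$ of each part. For a monomial $f$, equation (11) becomes
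$$\sum_{\gamma'}\eta_{\gamma'}^{s/\ell}\sum_{\gamma\sim\gamma'}c_\gamma f(x_\gamma)(\eta_\gamma/\eta_{\gamma'})^{s/\ell}=0.$$
Each $(\eta_\gamma/\eta_{\gamma'})^{1/\ell}$ here lies in $K$, because $K$ contains the $\ell$-th roots of unity. Since $\ell\nmid s$, the elements $\eta_{\gamma'}^s$ lie in distinct classes modulo $K^{*\ell}$. By Kummer theory, their $\ell$-th roots are linearly independent over $K$. So every inner sum vanishes.

Take one part as $\Sigma_{j+1}$ and its representative as $\gamma_{j+1}$. Since $(r+1)t_j\ge2(r+1)t_{j+1}$, this proves $(\mathrm A_{j+1})$.

At stage $J$, inequality (9) gives $H_K(\eta_\gamma)\le2H/t\le Q/20$. By (4), every $\eta_\gamma$ equals $1$, so $\Sigma_J=\{\gamma_J\}$. Taking $f=1$ and $z=1$ in $(\mathrm A_J)$ gives $c_{\gamma_J}=0$, a contradiction. ∎

## 4. Auxiliary units

We use the Golod–Shafarevich criterion with splitting conditions; see [Ma] or [TV, §5].

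> Let $\mathcal T$ be a finite set of finite primes of a number field $k$. Let $\mathrm{Cl}_{\mathcal T}$ be the class group modulo the classes of these primes, and let $E_{\mathcal T}$ be the group of $\mathcal T$-units. If
> $$\dim_{\mathbb F_2}\mathrm{Cl}_{\mathcal T}/2\ \ge\ 2+2\sqrt{\dim_{\mathbb F_2}E_{\mathcal T}/E_{\mathcal T}^2+1},$$
> then $k$ has an infinite Galois pro-$2$ extension that is unramified at all places, including the infinite ones, and in which every prime of $\mathcal T$ splits completely.

**Lemma 7.** *There is an absolute constant $C_0$ with the following property. For any primes $p,q$ and any power of two $d\ge2$, there is a totally real field $F$ of degree $d$, with $\Delta_F\le C_0^d$, in which $5$, $p$ and $q$ split completely.*

*Proof.* Take the $80$ smallest primes congruent to $1$ modulo $4$ other than $5,p,q$, and divide them into four blocks of $20$. The product of each block has a vector of Kronecker symbols at $5,p,q$, lying in $\{\pm1\}^3$. These four vectors are dependent. So there is a product $m$ of one or more blocks such that $5,p,q$ split in $k=\mathbb Q(\sqrt m)$. The integer $m$ is absolutely bounded.

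Let $\mathcal T$ consist of the at most six primes of $k$ above $5,p,q$. By genus theory the class group of $k$ has $2$-rank at least $19$, so $\mathrm{Cl}_{\mathcal T}$ has $2$-rank at least $13$. Also $\dim E_{\mathcal T}/E_{\mathcal T}^2\le8$. Thus the criterion applies.

An infinite pro-$2$ group has open subgroups of every $2$-power index. The corresponding fields are totally real and have root discriminant $\sqrt m$. ∎

A *$5$-unit* is an algebraic number that is a unit at every finite place not above $5$.

**Lemma 8.** *There is an absolute constant $C_1\ge5$ with the following property. Let $d\ge2$ be a power of two, let $p>C_1^d$ be prime, and let $\epsilon=\pm1$. If $\epsilon=-1$, assume that some integer of absolute value at most $e^d$ is a nonresidue modulo $p$.*

*Then there are a number field $M\subset\overline{\mathbb Q}_p$ of degree at most $2d$, with $M\mathbb Q_p/\mathbb Q_p$ unramified, and a group $U\subset M^*$ of $5$-units such that:*

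1. *the rank $m$ of $U$ satisfies $d/2\le m\le2d$;*
2. *$u^{p-\epsilon}$ reduces to $1$ for every $u\in U$;*
3. *for every $L\ge1$ there is $\Omega\subset U$ with $h^*(\Omega)\le8L$ and $\#\Omega\ge(L/C_1)^m$.*

*Proof.* In this proof $C$ denotes absolute constants, and $S$ denotes the set of places above $5$ and $\infty$. We take $C_1\ge C_0$. The field $F$ always comes from Lemma 7, with $q=5$ unless another $q$ is specified. We embed it in $\mathbb Q_p$.

If $\epsilon=1$, take $M=F$ and let $U$ be its group of $S$-units. This group has rank $2d-1$, and (1) gives $R_S\le C^d$. Lemma 4 gives the result.

Now let $\epsilon=-1$. We first construct $M=F(\sqrt\theta)$ such that $\theta$ is a nonsquare unit of $\mathbb Z_p$, $\Delta_M\le C^d$, and at least $d/2$ places of $F$ in $S$ split in $M$.

If $p\equiv3\pmod4$, take $\theta=-1$. All $d$ places above $5$ then split.

If $p\equiv1\pmod4$, then some prime $q\le e^d$ is a nonresidue modulo $p$. Choose $F$ with this $q$, and write $q\mathcal O_F=\mathfrak q_1\cdots\mathfrak q_d$. Minkowski's bound gives $x_0,\dots,x_d\in F^*$ and integral ideals $\mathfrak b_i$ with
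$$(x_i)=\mathfrak q_1\cdots\mathfrak q_i\,\mathfrak b_i,\qquad N\mathfrak b_i\le\Delta_F^{1/2}<p.$$
We may take $x_0=1$ and $x_d=q$. All the $x_i$ are units in $\mathbb Z_p$. Since $x_d/x_0$ is a nonresidue, some $x_i/x_{i-1}$ is a nonresidue.

Choose the sign in $\theta=\pm x_i/x_{i-1}$ so that $\theta$ is positive at $d/2$ or more real places. These places split in $M$, and $\theta$ is still a nonresidue. The relative discriminant of $M/F$ divides $4\mathfrak q_i\mathfrak b_i\mathfrak b_{i-1}$. Hence $\Delta_M\le4^dq\Delta_F^3\le C^d$. This completes the construction.

Let $\sigma$ generate $\operatorname{Gal}(M/F)$, and let $m$ be the number of places of $F$ in $S$ that split in $M$. The $S$-unit groups of $F$ and $M$ have ranks $2d-1$ and $2d-1+m$. Therefore
$$U=\{y/\sigma y:\ y\text{ an $S$-unit of }M\}$$
has rank $m$. Since $\sigma$ induces Frobenius on the residue field $\mathbb F_{p^2}$, property 2 holds.

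Lemma 4 gives a set of at least $L^{2d-1+m}/C^d$ $S$-units of $M$. Its image $\Omega$ in $U$ has $h^*(\Omega)\le8L$. It remains to bound the fibres of this map.

Two elements of a fibre differ by an $S$-unit $z$ of $F$ with $|\log\|z\|_v|\le2L$ at all places of $S$ except one fixed place. Divide $\mathbb R^{2d}$ into half-open cubes of side $1/3$. By the product formula, the logarithmic vectors of these $z$ meet at most $C^dL^{2d-1}$ cubes.

If $z$ and $z'$ lie in the same cube, then $u=z/z'$ is a unit, because $\log5>1/3$. All conjugates of $u^2$ lie in $(0,2)$, so $|N_{F/\mathbb Q}(u^2-1)|<1$ and $u=\pm1$. Each fibre thus has at most $2C^dL^{2d-1}$ elements. Since $m\ge d/2$, property 3 follows for a large enough absolute $C_1$. ∎

## 5. Proof of Theorem 3

Here $C$ denotes constants depending only on $D_0$. Put
$$W=\lceil C_2\,n^2\log(pVB)\rceil,$$
where $C_2=C_2(D_0)$ is large and is chosen last. In both parts below, the quantities $r$, $Q$ and $\log(1+H_K(\xi))$ are at most $Cn^2\log(pVB)$, and $\log H\le Cn^2\log(pVB)+6\log W$. So $W$ is admissible in Proposition 6. We will also have $H\ge L\ge W\ge Q$.

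**(a)** Let $K=K_0(\sqrt{-3})$, of degree $D$, and replace $\mathfrak p$ by a prime of $K$ above it. Choose the least positive integer $\kappa$ such that
$$\kappa\ge2e_{\mathfrak p}/(p-1)\quad\text{and}\quad Q=\kappa\log N\mathfrak p\ge\max(2D,n).$$
Minimality gives $N\mathfrak p^{\kappa-1}\le C^n$. So the image of $\Gamma$ modulo $\mathfrak p^\kappa$ has order at most $C^ng$.

Take $\Omega$ from the definition of type, and put $H=DnL$. Then $H/Q\le DL$, so (2) follows from
$$L^n/V\ge C^ngW^6(2^{11}DL)^{n-1}.$$
This holds for $L=C_3^ngVW^6$ with a suitable $C_3=C_3(D_0)$. Proposition 6 then gives $\nu(\xi-1)\le C^ngVW^{13}$, which proves (a).

**(b)** Put
$$\tau=\frac1{30C_1},\qquad\delta=\frac{\tau}{2^{17}D_0}.$$
By (a), we may assume that $p$ is large in terms of $D_0$. Choose a power of two $d$ with
$$\delta\log p<d\le2\delta\log p.$$
Then $p^\delta<e^d$, $C_1^d<p$ and $30^{2d}<p$. Write $g=p-\epsilon$, and take $M,U,m$ from Lemma 8.

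Embed $K_0$ in $\overline{\mathbb Q}_p$ by means of $\mathfrak p$, and let $K=K_0M$, with the induced prime. The degree of $K$ satisfies $D\le2D_0d\le\frac12\log p$. The induced prime has ramification index at most $D_0$ and residue degree at most $2D_0$. So we may take $\kappa=1$, and then $\log p\le Q\le2D_0\log p$.

The image of $\Gamma U$ in the residue field has order at most $p+1$. The rank of $\Gamma U$ is $r=n+m-\rho\ge m$, where $\rho$ is the rank of $\Gamma\cap U$.

For $L\ge n$, choose $\Omega_0\subset\Gamma$ and $\Omega_1\subset U$ with
$$h^*(\Omega_0)\le L,\quad\#\Omega_0\ge\frac{(L/n)^n}{V},\qquad h^*(\Omega_1)\le8L,\quad\#\Omega_1\ge(L/C_1)^m.$$
Put $\Omega=\Omega_0\Omega_1$ and $H=18D_0dL$. Then $H\ge H_K(\Omega)$ and
$$2^{11}H/Q\le\tau L.$$

Two representations of an element of $\Omega$ differ by an element of $\Gamma\cap U$ with $h^*\le16L$. This group consists of $5$-units of $K_0$, so $\rho\le2D_0$. By Northcott's theorem its torsion subgroup has order at most $C$, and its nontorsion elements have height at least $1/C$. Packing balls for the height norm shows that it has at most $CL^\rho$ elements with $h^*\le16L$. Hence
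$$\#\Omega\ge\frac{L^r}{C\,n^nVC_1^m}.$$

The right side of (2) is at most $2pW^6\tau^{m-1}L^{r-1}$. Since $\tau C_1=1/30$, condition (2) holds for
$$L=C_4\,n^nVW^6\,p\,30^{-m},$$
with a suitable $C_4=C_4(D_0)\ge1$. This choice has $L\ge\max(n,W)$, because $30^m<p$. Proposition 6 gives
$$\nu(\xi-1)\le3^{n+m}W^7\cdot18D_0dL\le(Cn)^nVW^{14}\,p\,10^{-m}.$$
Finally, $10^{-m}\le10^{-d/2}\le e^{-d}\le p^{-\delta}$. This proves (b). ∎

From now on, $\delta$ denotes the constant of Theorem 3 for $D_0=6$. We prove Theorems 1 and 2 with $c=\delta/10$.

## 6. Proof of Theorem 1

Implied constants in this section may depend on $\alpha$ and $\beta$. Assume $|\alpha|\ge|\beta|$, so that $|\alpha|>1$. We use two known facts about the integer $\Phi_n=\Phi_n(\alpha,\beta)$, valid for large $n$ [St, Lemmas 1 and 7 of the arXiv version].

- Every prime factor of $\Phi_n$ is congruent to $\pm1$ modulo $n$, except possibly for one prime that divides $n$ and occurs to the first power.
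- We have $\log|\Phi_n|\ge\frac12\varphi(n)\log|\alpha|$.

Put $\gamma=\alpha/\beta$ and $K_0=\mathbb Q(\gamma)$. Since $\gamma+\gamma^{-1}\in\mathbb Q$, either $\gamma$ is rational or it is quadratic with conjugate $\gamma^{-1}$. The group $\langle\gamma\rangle$ has type $(1,\max(1,2h(\gamma)))$.

Let $p$ be a large prime and let $\mathfrak p\mid p$ in $K_0$. If $\mathfrak p$ has degree one, then $\gamma^{p-1}\equiv1\pmod{\mathfrak p}$. Otherwise $p$ is inert and $\gamma^{p+1}\equiv1\pmod{\mathfrak p}$. In that case the discriminant of $K_0$ is a nonresidue modulo $p$, and its absolute value is at most $p^\delta$. In either case, Theorem 3(b) gives
$$\operatorname{ord}_{\mathfrak p}(\gamma^n-1)\ll p^{1-\delta}\log^{14}(pn). \tag{12}$$
Taking $\gamma=a/b$ and $n=p-1$ proves the last assertion of Theorem 1.

Let $n$ be large and suppose that $P(\Phi_n)\le y:=n^{1+\delta/2}$. The primes $p\le y$ with $p\equiv\pm1\pmod n$ number $O(y/n)$, and all of them are large. For each of them, $\operatorname{ord}_p\Phi_n\le\operatorname{ord}_{\mathfrak p}(\gamma^n-1)$, because $\Phi_n$ divides $\alpha^n-\beta^n$ and $p\nmid\alpha\beta$. By (12),
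$$\varphi(n)\ll\log|\Phi_n|\ll\log n+\frac yn\,y^{1-\delta}\log^{15}n\ll n^{1-\delta^2/2}\log^{15}n.$$
For large $n$ this contradicts $\varphi(n)\gg n/\log\log n$. Thus $P(\Phi_n)>n^{1+\delta/2}$.

The assertion about $a^n-b^n$ follows after dividing $a$ and $b$ by their greatest common divisor. ∎

## 7. Proof of Theorem 2

Let $v_p$ be the valuation on $\overline{\mathbb Q}_p$ with $v_p(p)=1$. By [MP], the Faltings height of $E$ is $O(N\log N)$. Hence $h(j)\ll N\log N$, and we may assume that $N$ is large.

**Reduction to the denominator of $j$.** For a minimal equation, $v_p(c_4)$ and $v_p(c_6)$ cannot both exceed a certain absolute constant. Since $1728\Delta=c_4^3-c_6^2$ and $j=c_4^3/\Delta$, it follows that
$$v_p(\Delta)=n_p+\min\big(3v_p(c_4),v_p(\Delta)\big)=n_p+O(1),\qquad n_p:=\max(0,-v_p(j)).$$
As $\sum_{p\mid N}\log p\le\log N$, it suffices to prove
$$n_p\ll_\varepsilon N^{1-\delta/8+\varepsilon}. \tag{13}$$
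Fix a prime $p$ with $n_p>2$. Then $p\mid N$.

**A number close to $1$.** Write $E$ as $y^2=f(x)$ with $f\in\mathbb Q[x]$ a monic cubic. Number its roots $e_1,e_2,e_3\in\overline{\mathbb Q}_p$ so that $e_1,e_2$ are a closest pair. Put $K_0=\mathbb Q(e_1,e_2,e_3)$, with induced prime $\mathfrak p$. Then
$$\lambda=\frac{e_1-e_3}{e_2-e_3}\quad\text{satisfies}\quad j=256\frac{(\lambda^2-\lambda+1)^3}{\lambda^2(1-\lambda)^2}.$$
By the ultrametric inequality, $\lambda$ is a $\mathfrak p$-adic unit. Hence $v_p(\lambda-1)\ge n_p/2>1$. Since $\lambda\ne1$, it is not a root of unity. So $\xi=\lambda^6$ is not a root of unity, and
$$n_p\le2\operatorname{ord}_{\mathfrak p}(\xi-1),\qquad h(\xi)\ll N\log N. \tag{14}$$
Moreover, $\{e_1,e_2\}$ is the unique closest pair. The decomposition group of $\mathfrak p$ is therefore trivial or generated by the transposition of $e_1$ and $e_2$.

Let $S$ denote the set of places dividing $2N\infty$, and let $s$ be the number of primes dividing $2N$. The formula for $j$ holds for every ordering of the roots. It shows that all ratios of differences of distinct roots are $S$-units.

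**A group containing $\xi$.** We define a field $k$ of degree at most $3$ and a homomorphism $\pi$ from the $S$-units of $k$ to $K_0^*$.

(i) Suppose that $e_1$ and $e_2$ are conjugate over $\mathbb Q$. Let $k=\mathbb Q(e_1)$, let $\sigma:k\to K_0$ send $e_1$ to $e_2$, and put $\pi(y)=y/\sigma y$. Since $k$ has prime degree, $\ker\pi$ is the group of rational $S$-units. The element
$$y_0=\frac{f'(e_1)^3}{\operatorname{disc}f}=\frac{(e_1-e_2)(e_1-e_3)}{(e_2-e_3)^2}$$
is an $S$-unit of $k$, and $\pi(y_0^2)=\xi$.

(ii) Otherwise $f$ is reducible, $[K_0:\mathbb Q]\le2$, and $p$ splits completely in $K_0$. Let $k=K_0$ and let $\pi$ be the inclusion.

In both cases, let $\Gamma$ be the group of $\mathfrak p$-adic units in the image of $\pi$. It contains $\xi$. Its rank $n$ satisfies $1\le n\le n'\le3s+2$, where $n'$ is the rank of the $S$-units of $k$.

We determine a type for $\Gamma$. For $L\ge1$, apply $\pi$ to the set given by Lemma 4. The image has $h^*\le4n'L$. In case (i) the rank drops by $s$. Each fibre then has at most $2(7L)^s$ elements, since the quotient of two of its members is a rational $S$-unit whose exponents have absolute value at most $3L$.

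If $\operatorname{ord}_{\mathfrak p}$ is not identically zero on the image of $\pi$, then passing to $\Gamma$ lowers the rank by one more. On our set, $\operatorname{ord}_{\mathfrak p}$ takes $O(n'L)$ values. In this case keep the elements with the most frequent value, and divide them by one of their number.

In all cases we obtain a subset of $\Gamma$ with $h^*\le8n'L$ and with at least $L^n/(C^sR_S)$ elements, where $C$ is absolute. Replace $L$ by $nL/(8n')$, using the set $\{1\}$ when this number is less than $1$. Since $(8n'/n)^n\le e^{8n'}$, the group $\Gamma$ has type $(n,V)$ with $V=C^s\max(1,R_S)$, for a larger absolute $C$.

**The size of $V$.** Let $q\ge5$ be prime. The exponent of $q$ in $\Delta_k$ is at most $2$, by tameness. It is $0$ if $E$ has good reduction at $q$. It is at most $1$ if the reduction is multiplicative, since inertia then acts on $E[2]$ through a group of order at most $2$. The exponents of $2$ and $3$ are bounded. Hence
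$$\Delta_k\ll N,\qquad\text{and}\qquad\Delta_k\ll N/p\ \text{ if $p$ is unramified in }K_0.$$
By (1) and the estimate $\prod_{q\mid2N}C(3\log q)^3\ll_\varepsilon N^\varepsilon$, we get
$$V\ll_\varepsilon\Delta_k^{1/2}N^\varepsilon.$$
Together with (14), this shows that $\log(pVB)\ll\log N$ in Theorem 3.

If the decomposition group is nontrivial, then we are in case (i), and its generator sends each $\gamma\in\Gamma$ to $\gamma^{-1}$. We now distinguish three cases.

**Case 1: $p$ ramifies in $K_0$.** The generator acts trivially on the residue field, so $\gamma^2\equiv1\pmod{\mathfrak p}$ for all $\gamma\in\Gamma$. Theorem 3(a) with $g=2$ gives $n_p\ll_\varepsilon N^{1/2+\varepsilon}$.

**Case 2: $p$ is unramified and $p\le N^{1-\delta/4}$.** We may take $g=p-1$ if the decomposition group is trivial, and $g=p+1$ otherwise. Theorem 3(a) gives
$$n_p\ll_\varepsilon p\,(N/p)^{1/2}N^\varepsilon\le N^{1-\delta/8+\varepsilon}.$$

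**Case 3: $p$ is unramified and $p>N^{1-\delta/4}$.** Take $g$ as in Case 2. If $g=p+1$, then Frobenius is a transposition, so $p$ is inert in $\mathbb Q(\sqrt{\operatorname{disc}f})$. The discriminant of this field is thus a nonresidue modulo $p$. The field ramifies only at primes dividing $2N/p$, so this discriminant has absolute value at most $8N/p$. For large $N$ we have $8N/p\le p^\delta$. Hence Theorem 3(b) applies for either value of $g$.

The integer $N/p$ has at least $s-2$ distinct prime factors, so $(s-2)!\le N/p$. Since $n\le3s+2$, this gives $(Cn)^n\ll_\varepsilon(N/p)^3N^\varepsilon$. Therefore
$$n_p\ll_\varepsilon p^{1-\delta}(N/p)^{7/2}N^\varepsilon\le N^{1-\delta+7\delta/8+\varepsilon}=N^{1-\delta/8+\varepsilon}.$$

This proves (13) in every case, and Theorem 2 follows. ∎
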